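# Gromov's codimension-two conjecture for uniformly mean convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov conjectured that a domain $X\subset\mathbb R^n$ with boundary mean curvature at least $n-1$ admits a self-map with $(n-2)$-dimensional image and displacement bounded in terms of $n$. He expected the best bound to be $1$. We prove the conjecture for all $n\ge4$, even for the intrinsic distance of $X$. For the Euclidean distance and $n\ge5$, the best constant lies between $1$ and $1.07$ and tends to $1$ as $n\to\infty$. For maps into $\mathbb R^n$ it equals $1$ for every $n\ge4$.

## 1. Introduction

Throughout, $X\subsetneq\mathbb R^n$ is a closed connected domain with smooth boundary, possibly unbounded. We write $H$ for the sum of the principal curvatures of $\partial X$, so the unit ball has $H=n-1$. The length metric of $X$ is $\operatorname{dist}_X$.

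**Conjecture** (Gromov [G, Conjecture 2]). If $H\ge n-1$, there is a continuous map $R:X\to X$ whose image has dimension at most $n-2$ and which satisfies $\operatorname{dist}(x,R(x))\le \mathrm{const}_n$, "with the best expected $\mathrm{const}_n=1$".

### Previous results

The case $n=2$ is elementary. Gromov [G] proved a related sharp filling radius bound. For $n=3$, Wang and Zhu [WZ] constructed a Morse function whose level components have intrinsic diameter less than $49$ when $H\ge1$. This gives the conjecture for $n=3$, because a graph can be mapped back into $X$ along short paths. Conjecture 1 of [G], on disconnected boundaries, was recently proved by Ge [Ge] and by Xue [X].

In higher dimensions, the closest results I know are the preprints [O1, O2]. They bound the Urysohn $(n-2)$-width of complete manifolds with uniformly positive scalar curvature, pointwise or spectral, by a dimensional constant. By doubling, they can be expected to bound the Urysohn width of $X$ as well. However, they give neither a sharp nor a dimension-free constant, and their maps go to an abstract complex. For $n\ge4$, a width bound does not by itself supply a map back into $X$.

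### New results

Assume $H\ge n-1$.

**Theorem 1.** For $n\ge4$ there is a continuous map $R:X\to X$, with image in an $(n-2)$-dimensional polyhedron, such that $\operatorname{dist}_X(x,R(x))\le C_n$ for all $x$. The constant depends only on $n$.

Let $c_n$ be the infimum of the constants for which the conjecture holds with the Euclidean distance.

**Theorem 2.** For $n\ge5$,
$$1\le c_n\le\min\Big\{\sqrt{8/7},\ 1+\frac{800\log n}{n-1}\Big\}<1.07 .$$
Also $c_4\le2\sqrt{8/7}$. If $n\ge5$ and $X$ has inradius at most $\sqrt2-1$, the self-map can be chosen with $|R(x)-x|\le1$.

The inradius of $X$ is always at most $1$. If the image may leave $X$, we obtain the sharp constant for every inradius.

**Theorem 3.** Let $n\ge4$, and let $X$ have inradius at most $\rho\le1$. For every $\varepsilon>0$ there is a continuous map $R:X\to\mathbb R^n$, with image in an $(n-2)$-dimensional polyhedron, such that
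$$|R(x)-x|\le\sqrt{2\rho-\rho^2}+\varepsilon .$$
The constant $\sqrt{2\rho-\rho^2}$ is optimal for every $\rho$.

I do not prove the exact equality $c_n=1$ for self-maps.

### Method

Birindelli, Galise and Ishii [BGI] turn curvature inequalities for a boundary into viscosity conditions on the zero set of a supersolution. Conversely, they show that the distance to such a set is a supersolution [BGI, Theorem 3]. Mean convexity is their case $\mathcal P^-_{n-1}$.

We apply this idea to two pieces of $\partial X$ at once, which gives a maximum principle on the set equidistant from them. This is a local quantitative form of the Frankel–Lawson argument [F, L]. It shows that the shortest segments from a point to $\partial X$ can be deformed into one another through small paths. We then push the $1$-skeleton of a fine triangulation out of $X$ and retract onto the dual $(n-2)$-skeleton.

## 2. A maximum principle on equidistant sets

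After scaling $X$ by $1/\lambda$, we assume from now on that
$$H\ge(n-1)\lambda,\qquad\lambda>1 .$$
Displacements are multiplied by $\lambda$ when we scale back.

Put $Z=\mathbb R^n\setminus\operatorname{int}X$ and $d=\operatorname{dist}(\cdot,Z)$. Let $N(x)$ be the set of points of $Z$ nearest to $x$. For $x\in X$ let $B_x=\bar B(x,d(x))\subset X$. Comparing curvatures at a point of $N(x)$ gives $d\le1/\lambda<1$. The map $N$ is upper semicontinuous. On each bounded set there is $d_*>0$ such that $N(x)$ is a single point whenever $d(x)<d_*$.

For $c\in\mathbb R^n$ set
$$\sigma_c(x)=(1-d(x))^2-|x-c|^2 .$$
If $\sigma_c(x)\ge0$, then $1-(d(x)+|x-c|)^2\ge\sigma_c(x)$. Hence
$$\sigma_c(x)\ge s\ge0\quad\Longrightarrow\quad B_x\subset\bar B(c,\sqrt{1-s}).\tag{1}$$

**Lemma 4.** Let $x\in\operatorname{int}X$, $z\in N(x)$, $t=d(x)$ and $\nu=(x-z)/t$. There is a smooth map $\zeta$ from a neighbourhood of $x$ to $\partial X$, with $\zeta(x)=z$, such that $\phi(y)=|y-\zeta(y)|$ satisfies at $x$
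$$\phi=t,\qquad\nabla\phi=\nu,\qquad D^2\phi\,\nu=0,\qquad(1-t)\Delta\phi\le-(n-1)\lambda.\tag{2}$$

*Proof.* Take $z=0$ and $\nu=e_n$. Write $\partial X$ locally as the graph of $f$, with $f(0)=0$, $\nabla f(0)=0$ and $\Delta f(0)=H(z)$. Put $b=1/(1-t)$ and $\zeta(y',y_n)=(by',f(by'))$. Then
$$\phi(y)=y_n-\frac{b^2}2D^2f(0)(y',y')+\frac{(b-1)^2}{2t}|y'|^2+O(|y-x|^3).$$
Therefore $(1-t)\Delta\phi(x)=\big((n-1)t-H(z)\big)/(1-t)\le-(n-1)\lambda$. ∎

**Lemma 5.** Let $\phi_1,\phi_2$ satisfy (2) at $x$, with the same $t\in(0,1)$ and distinct unit vectors $\nu_1,\nu_2$. On $T=(\nu_1-\nu_2)^\perp$ consider the positive definite form
$$g(\xi)=|\xi|^2-\langle\nu_1,\xi\rangle^2=|\xi|^2-\langle\nu_2,\xi\rangle^2 .$$
If $\psi$ is smooth and $\psi-\min_i(1-\phi_i)^2$ has a local minimum at $x$, then
$$\operatorname{tr}_g\big(\tfrac12D^2\psi(x)-I\big)\big|_T\ge(n-1)(\lambda-1).\tag{3}$$
Moreover $g(\xi)=|\xi|^2-\langle\omega,\xi\rangle^2$, where $\omega=\nabla\psi(x)/(2(1-t))$.

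*Proof.* Put $F_i=\psi-(1-\phi_i)^2$. Since $\max(F_1,F_2)$ has a local minimum, some convex combination $F=\theta F_1+(1-\theta)F_2$ is critical at $x$. This says $\omega=-\theta\nu_1-(1-\theta)\nu_2$, which gives the last assertion.

Near $x$, the set $\{\phi_1=\phi_2\}$ is a smooth hypersurface with tangent space $T$, and $F$ has a local minimum on it. Hence $D^2F|_T\ge0$. On $T$ we have
$$\tfrac12D^2F_i=\big(\tfrac12D^2\psi-I\big)+g+(1-t)D^2\phi_i .$$
For both values of $i$, orthogonal projection is an isometry from $(T,g)$ onto $\nu_i^\perp$. Since $D^2\phi_i\,\nu_i=0$, it follows that $\operatorname{tr}_gD^2\phi_i=\Delta\phi_i$. Taking traces gives (3). ∎

Call a smooth function $\psi$ *admissible at* $x$ if $M=\frac12D^2\psi(x)-I$ is nonnegative and
$$\operatorname{tr}M<(n-1)(\lambda-1)\Big((1-d(x))^2-\tfrac14|\nabla\psi(x)|^2\Big).\tag{4}$$
For $t=d(x)$ this gives $|\omega|<1$ and $\operatorname{tr}M/(1-|\omega|^2)<(n-1)(\lambda-1)$. So the local minimum in Lemma 5 cannot occur. In particular, $|x-c|^2$ is admissible wherever $\sigma_c>0$.

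**Lemma 6.** Let $x\in\operatorname{int}X$. Let $\kappa$ be a locally constant function on a neighbourhood of $N(x)$ in $\partial X$, not constant on $N(x)$. Let $\psi$ be admissible at $x$, and put $\sigma=(1-d)^2-\psi$. Then there are points $y$ arbitrarily close to $x$ such that $\sigma(y)>\sigma(x)$ and $\kappa$ is not constant on $N(y)$.

*Proof.* Split $N(x)$ into nonempty compact sets $N_1,N_2$ with disjoint sets of $\kappa$-values. Choose small compact neighbourhoods $A_i\subset\partial X$ of $N_i$ with the same property, and put $d_i=\operatorname{dist}(\cdot,A_i)$.

The $N_i$ are disjoint subsets of one sphere about $x$. So we can arrange that, for some $\eta>0$ and all $y$ near $x$:

- $N(y)\subset A_1\cup A_2$;
- unit vectors pointing from $y$ to $A_1$ and to $A_2$ have inner product at most $1-\eta$;
- $|\nabla\psi(y)|<2(1-d_i(y))$ for $i=1,2$.

Lemma 4, applied to points of $N_1$ and $N_2$, gives functions $\phi_i\ge d_i$ near $x$. By Lemma 5 there are points $y$ arbitrarily close to $x$ at which $(1-d_i)^2-\psi>\sigma(x)$ for both $i$.

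Suppose $d_1(y)\ge d_2(y)$, and move $y$ at unit speed towards a nearest point of $A_1$. Then $(1-d_1)^2-\psi$ increases, and $d_1-d_2$ decreases at rate at least $\eta$. Within distance $2|y-x|/\eta$ we reach a point where $d_1=d_2=d$. This point has the required properties. ∎

The first consequence is an analogue of Ros's two-piece property [R].

**Proposition 7.** If $p\in\operatorname{int}X$ and $r>\sqrt{2d(p)-d(p)^2}$, then $N(p)$ lies in one component of $\partial X\cap B(p,r)$.

*Proof.* Let $\kappa$ label these components, and let $K=\{x\in X:\sigma_p(x)\ge\sigma_p(p)\}$. By (1), $\kappa$ is defined near $N(x)$ for every $x\in K$. The set of $x\in K$ for which $\kappa$ is not constant on $N(x)$ is compact and lies in $\operatorname{int}X$. By Lemma 6, $\sigma_p$ has no maximum on this set. So the set is empty. ∎

## 3. Proof of Theorem 3

We use the following standard fact. Let $S$ be the $1$-skeleton of a locally finite linear triangulation of an open set $O\subset\mathbb R^n$. In the barycentric subdivision, let $P$ be the subcomplex spanned by the barycentres of simplices of dimension at least $2$. Then $\dim P=n-2$. Projection along join lines gives a retraction
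$$\pi:O\setminus S\to P\tag{5}$$
that moves each point within a simplex.

**Mapping the skeleton out of $X$.** Put $r=\sqrt{2\rho-\rho^2}$ and triangulate $\mathbb R^n$ with mesh less than $\varepsilon$. Let $e$ be an edge with a vertex $v$. For each $x\in e$, the set $N(x)$ lies in one path component of $Z\cap B(v,r+2\varepsilon)$. This is Proposition 7 if $x\in\operatorname{int}X$, and is trivial otherwise. By upper semicontinuity, the component is locally constant in $x$, hence constant along $e$.

Choose $z(v)\in N(v)$ at each vertex and extend along the edges inside these components. After a small perturbation we obtain
$$z:S\to\mathbb R^n\setminus X,\qquad|z(s)-s|<r+3\varepsilon,$$
with $z$ linear on the edges of a locally finite subdivision of $S$.

**Extending to an ambient isotopy.** Put $F_t(s)=s+t(z(s)-s)$. Coplanar quadruples of points have codimension $n-2\ge2$ in $(\mathbb R^n)^4$. So for a generic choice of the values of $z$ at the vertices, no four vertices have coplanar images at any time $t\in(0,1]$. Then every $F_t$, $0\le t\le1$, is a piecewise linear embedding. It is locally bi-Lipschitz, uniformly in $t$.

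The velocity $V(F_t(s),t)=z(s)-s$ is therefore a locally Lipschitz function on a closed subset of $\mathbb R^n\times[0,1]$. Extend it to a locally Lipschitz field, and compose with the projection onto $\bar B(0,r+3\varepsilon)$. The time-one map $\Psi$ of this field moves points by at most $r+3\varepsilon$, and $\Psi(S)=z(S)$ misses $X$.

Thus $R=\pi\circ\Psi^{-1}$ is defined on $X$ and has displacement at most $r+4\varepsilon$. Taking $\lambda$ close to $1$ proves the upper bound.

**Optimality.** For $|a|=1-\rho$ and large $k$, consider
$$X_k=\Big\{\tfrac1k\log\big(e^{k|x-a|^2}+e^{k|x+a|^2}\big)\le1\Big\}.$$
On $X_k$ the defining function has Hessian at least $2I$ and gradient of norm at most $2$. So all principal curvatures are at least $1$. The inradius is at most $\rho$, and $X_k$ contains a flat $(n-1)$-disc $D$ of radius $r_k\to r$.

Suppose $R$ moves $D$ by less than $r_k$ and $\dim R(D)\le n-2$. Using the nerve of a fine cover, we may assume that $R(D)$ lies in a finite $(n-2)$-dimensional polyhedron. By degree theory, the projection of $R(D)$ to the plane of $D$ contains a neighbourhood of the centre. This is impossible. ∎

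The case $\rho=1$ also shows that $c_n\ge1$.

## 4. From path spaces to self-maps

In this section, distances and diameters in $X$ are either all Euclidean or all intrinsic. For $p\in\operatorname{int}X$, let $\mathcal P_p(C)$ be the space of paths in $X$ from $p$ to $\partial X$ of diameter less than $C$, with the uniform topology. It is locally path connected, since $X$ is a manifold with boundary.

Say that $X$ has *property* $\mathrm P(C)$ if, for every $p$, all segments $[p,z]$ with $z\in N(p)$ lie in a single path component of $\mathcal P_p(C)$.

**Proposition 8.** Assume $\mathrm P(C)$ and let $\varepsilon>0$. For $n\ge4$ there is a continuous $R:X\to X$ with image in an $(n-2)$-dimensional polyhedron. Its displacement is at most $C+6\varepsilon$ if $n\ge5$, and at most $2C+6\varepsilon$ if $n=4$.

The proof is a simple case of Bing's radial engulfing. We use piecewise linear (PL) general position and the following elementary engulfing lemma [S; Ru].

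> **(E)** Let $Q\subset\mathbb R^n$ be a PL arc or $2$-disc. Let $Q_0$ be an endpoint or a boundary arc, respectively. If $U\supset Q_0$ and $W\supset Q\setminus Q_0$ are open, there is a homeomorphism $\Psi$ with compact support in $W$ such that $\Psi(U)\supset Q$.

One proves (E) by collapsing $Q$ to $Q_0$ and stretching $U$ across the collapsed simplices in reverse order.

*Proof of Proposition 8.* Let $\iota:X\to\operatorname{int}X$ push a collar inwards by less than $\varepsilon$. Its image is closed in $\mathbb R^n$. Put $U=\operatorname{int}X\setminus\iota(X)$. Triangulate $\operatorname{int}X$ so that each simplex has diameter less than $\varepsilon$ and less than its distance to $\partial X$. Let $S$ be the $1$-skeleton.

*Step 1: a homotopy of $S$ into $U$.* Choose a shortest segment to $\partial X$ from each vertex. On an edge where $N$ is single-valued, the shortest segments form a continuous family.

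On any other edge $e$, consider the space of paths of diameter less than $C$ from $e$ to $\partial X$. By $\mathrm P(C)$, the component containing $[x,z]$, for $x\in e$ and $z\in N(x)$, does not depend on $z$. It is therefore locally constant in $x$, hence constant. So the two chosen segments are joined by a family $\gamma_s$, $s\in e$. Prefix $\gamma_s$ with the segment $[s,\gamma_s(0)]$.

This defines a homotopy from the inclusion of $S$ to a map into $\partial X$. Pushing it slightly inwards gives
$$F:S\times[0,1]\to\operatorname{int}X,\qquad F(s,0)=s,\qquad F(S\times1)\subset U,$$
with tracks of diameter less than $C+\varepsilon$. We can take $F$ proper, since tracks starting near $\partial X$ stay near $\partial X$.

*Step 2: general position.* Perturb $F$, relative to $S\times0$, to a PL map in general position. For $n\ge5$ it is an embedding. For $n=4$ it has a locally finite set of double points. We may assume that their preimages have $0<t<1$ and lie over distinct non-vertex points of $S$.

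Subdivide the graph $S$ finely. Each square $Q_e=F(e\times[0,1])$ is then an embedded disc of diameter less than $C+\varepsilon$. Different squares meet only along common sides, with one exception: when $n=4$, a square may cross one other square, its *partner*, at an interior point.

*Step 3: engulfing.* Put $I_v=F(v\times[0,1])$, $G_0=F(S\times1)$ and $G_1=G_0\cup\bigcup_vI_v$. Choose locally finite families of open subsets of $\operatorname{int}X$,
$$W_v\supset I_v\setminus G_0,\qquad W_e\supset Q_e\setminus G_1,$$
lying in the $\varepsilon$-neighbourhoods of $I_v$ and $Q_e$ respectively, such that:

- the $W_v$ are pairwise disjoint and miss $G_0$;
- the $W_e$ are pairwise disjoint except for partners, and $W_e$ misses $G_1\cup(S\setminus e)$;
- $W_v\cap W_e=\emptyset$ unless $v\in e$.

Applying (E) to all the $I_v$ gives a homeomorphism $\Psi_0$ of $\operatorname{int}X$ with $\Psi_0(U)\supset G_1$. Next apply (E) to all the $Q_e$, treating two partners one after the other. The move for $Q_e$ fixes $G_1$ and all other edges of $S$. So the composite $\Psi$ of all these moves satisfies $\Psi(U)\supset S$.

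If $\Psi(x)\ne x$, then $x$ and $\Psi(x)$ lie in the $\varepsilon$-neighbourhood of one square or of one pair of partners. Since $\Psi(\iota(X))$ misses $S$, the map $R=\pi\circ\Psi\circ\iota$, with $\pi$ from (5), has the required properties. ∎

## 5. Proof of Theorem 2

Fix $p\in\operatorname{int}X$ and $C>d(p)$. Call the path components of $\mathcal P_p(C)$ *colours*.

A *stem* is a polygonal path $\gamma$ in $X$ from $p$ to a point $y$, such that $\gamma*[y,z]\in\mathcal P_p(C)$ for every $z\in N(y)$. It is *split* if these paths do not all have the same colour. Otherwise it has a well-defined colour. Colours are open and $N$ is upper semicontinuous, so:

> **(O)** In a continuous family of stems, being unsplit with a given colour is an open condition.

To prove $\mathrm P(C)$, we must show that the constant stem at $p$ is not split. All stems lie in a bounded set, so the endpoints of split stems satisfy $d\ge d_*>0$. These definitions and the next lemma apply to both distances.

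**Lemma 9.** Let $\gamma$ be a split stem ending at $y$. Given a smooth $\psi$, put $\sigma=(1-d)^2-\psi$ and
$$K=\{x\in X:\ |x-y|\le d(x)+d(y),\ \sigma(x)\ge\sigma(y)\}.$$
Suppose that, for each $x\in K$, $\psi$ is admissible at $x$ and $\gamma*[y,x]$ is a stem. Then there is $y'\in K$ with $|y'-y|=d(y)+d(y')$ such that $\gamma*[y,y']$ is split.

Since $[y,x]\subset B_y\cup B_x\subset X$, the stem hypothesis concerns only diameters.

*Proof.* By (O), the points $x\in K$ that give split stems form a compact set, which contains $y$. Let $y'$ maximize $\sigma$ on it, and suppose $|y'-y|<d(y)+d(y')$.

Shortest segments from $y'$ meet $\partial X$ only at their ends, and do so transversally. Hence $\gamma*[y,x]*[x,z]\in\mathcal P_p(C)$ for all $x$ in a small ball about $y'$ and all $z\in\partial X$ near $N(y')$. The colour of this path is a locally constant function $\kappa(z)$ of $z$ alone. Lemma 6 now contradicts maximality. ∎

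With $\psi=|x-y|^2$, the conclusion $\sigma_y(y')\ge\sigma_y(y)$ becomes
$$d(y')\le q(d(y)),\qquad q(t)=\frac{t(1-t)}{1+t}\le3-2\sqrt2 .\tag{6}$$

In the rest of this section, diameters are Euclidean.

### 5.1. The dimension-free bound

Define
$$f(t)=2-\frac{2(1+t^4)}{(1+t)^2}.$$
For $q=q(t)$, direct calculation gives
$$f(t)=2(2q-q^2)+(t+q)^2=(2t-t^2)+(2q-q^2).$$
We have $\max_{[0,1]}f<8/7$, because
$$7(1+t^4)-3(1+t)^2=7\big(t^2-\tfrac12\big)^2+\big(2t-\tfrac32\big)^2>0 .$$
Also $f<1$ on $[0,\sqrt2-1]$.

**Claim.** If $t=d(p)$ and $C^2>f(t)$, the constant stem is not split.

Suppose it is split. Apply Lemma 9 with $\psi=|x-p|^2$. By (1), the paths involved have length at most $\sqrt{2t-t^2}<C$. We obtain a split stem $[p,y_1]$ with $d(y_1)\le q(t)$ and $|y_1-p|=t+d(y_1)$.

We now consider split stems $\gamma$, ending at $y$ and contained in a ball $\bar B(c,r)$, for which
$$E:=1-\sigma_c(y)+r^2\le f(t)/2 .$$
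The segment $[p,y_1]$, with the ball having it as a diameter, is one such stem.

Given such a stem, take $\psi=|x-c|^2+\theta|x-y|^2$. On the set $K$ of Lemma 9 we have $|x-y|\le2$ and
$$\sigma_c(x)\ge\sigma_c(y)+\theta|x-y|^2\ge3/7 .$$
So $\psi$ is admissible on $K$ for a small fixed $\theta=\theta(n,\lambda)>0$.

By (1), $B_x\subset\bar B(c,r_1)$ for $x\in K$, where $r_1^2=1-\sigma_c(y)$. Since $(r+r_1)^2\le2E<C^2$, each $\gamma*[y,x]$ is a stem. Lemma 9 gives a new endpoint $y'$.

If $|y'-c|\le r$, keep the same ball. Otherwise replace it by the smallest ball $\bar B(c',r')$ containing it and $y'$, as in the enclosing-ball algorithm of [ZC]. Then $|y'-c'|=r'=\frac12(r+|y'-c|)$, so
$$|y'-c'|^2+r'^2\le|y'-c|^2+r^2 .$$
In either case $E$ decreases by at least $\theta|y'-y|^2\ge4\theta d_*^2$. The step can be repeated indefinitely, although $E\ge0$. This contradiction proves the claim.

Proposition 8, with $\lambda$ close to $1$ and $\varepsilon$ small, now gives all the upper bounds of Theorem 2 except the logarithmic one.

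### 5.2. Large dimensions

By §5.1 we may assume $n\ge15$. Put
$$k=400\log n,\qquad\lambda=1+\frac{2k}{n-1},\qquad\tau=n^{-2}.$$
We prove $\mathrm P(C)$ for every $C>1$. By Proposition 8, this gives $c_n\le\lambda$.

Take $p=0$. For $y\in X$ define
$$\psi_y(x)=\frac1k\log\Big(e^{k(|x|^2-|y|^2)}+e^{k(|x-y|^2-1/200)}\Big).$$
Let $L_y$ be the compact subset of $X$ on which $(1-d)^2-\psi_y$ is at least its value at $y$. Since $\psi_y(y)\le\tau<1/200$, every $x\in L_y$ satisfies
$$\sigma_0(x)\ge\sigma_0(y)-\tau,\qquad\sigma_y(x)\ge(1-d(y))^2-0.01 .\tag{7}$$

For some $\mu=\mu(x)\in(0,1)$ we have
$$\tfrac12\nabla\psi_y=x-\mu y,\qquad\tfrac12D^2\psi_y-I=2k\mu(1-\mu)\,y\otimes y,$$
and
$$(1-d)^2-|x-\mu y|^2=(1-\mu)\sigma_0+\mu\sigma_y+\mu(1-\mu)|y|^2 .$$
As $(n-1)(\lambda-1)=2k$, the function $\psi_y$ is admissible on $L_y$ whenever both right-hand sides in (7) are positive.

Suppose the constant stem is split. As in §5.1, we obtain a split stem $[0,y_1]$ with
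$$d(y_1)\le0.172,\qquad\sigma_0(y_1)\ge(1-1/\lambda)^2>2\tau .$$

Apply Lemma 9 with $\psi_{y_1}$. The stem hypothesis holds because $B_x\subset\bar B(0,1)\cap\bar B(y_1,1)$ on $L_{y_1}$. By (7), the new endpoint $y_2$ satisfies
$$\sigma_0(y_2)>\tau,\qquad d(y_2)\le q(0.172)+0.005<0.127,\qquad|y_2-y_1|<0.3 .$$

On $L=L_{y_2}$ we therefore have $\sigma_0>0$ and $\sigma_{y_2}\ge0.873^2-0.01>3/4$. By (1),
$$B_x\subset\bar B(0,1)\cap\bar B(y_2,\tfrac12)\qquad(x\in L).$$
This intersection also contains $y_1$, and its union with $\{0\}$ has diameter at most $1$. So every further polygonal extension in $X$ with vertices in $L$ is a stem.

By compactness, there is $\theta>0$ such that $\psi_{y_2}+\theta|x-y|^2$ is admissible on $L$ for all $y\in L$. Apply Lemma 9 repeatedly with this function, where $y$ is the current endpoint. The endpoints stay in $L$, and $(1-d)^2-\psi_{y_2}$ increases by at least $4\theta d_*^2$ at each step. This is impossible on a compact set, so Theorem 2 is proved. ∎

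## 6. Proof of Theorem 1

Diameters are now intrinsic, and we take $\lambda=2$. Iterating (6) gives steps of length $O(1/j)$, which just fail to be summable. The next lemma provides longer and more efficient steps where $X$ is thin.

**Lemma 10.** There are $\alpha,h_0\in(0,1)$, depending only on $n$, with the following property. Let $\gamma$ be a split stem of length at most $C-3$, ending at $y$, with $h=d(y)\le h_0$. Then $\gamma$ extends, by a path of length at most $2h^{1-\alpha}$, to a split stem whose endpoint has $d\le h-h^{2-2\alpha}/10$.

*Proof.* Let $a=a(n)\ge2$ be an integer, to be fixed in Step 4. Put
$$\alpha=\frac1{4a+8},\qquad\ell=h^{1-\alpha},\qquad\delta=\ell^2/10,\qquad\beta=h^{5/3}.$$
For small $h_0$ we have $\delta\ll\beta\ll h\ll\ell\ll1$. Every polygonal extension of $\gamma$ in $X$ of length at most $2\ell$ is a stem. Call these extensions *short*.

Suppose the lemma fails. Then every short extension ending where $d\le h-\delta$ is unsplit. By (O):

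> **(†)** If a continuous one-parameter family of short extensions joins unsplit stems of different colours, some member ends where $d>h-\delta$.

*Step 1: separating points.* Choose $z_\pm\in N(y)$ giving different colours. Apply (†) to the stems $\gamma*[y,x]$ with $x\in[z_-,z_+]$. It shows that this chord has half-length $h'\in(h-\delta,h]$. Choose coordinates $x=(x',x_n)$ with $z_\pm=\pm h'e_n$, and write
$$x^\pm=x\pm\tfrac h2e_n,\qquad m(x)=\max\big(d(x^+),d(x^-)\big).$$

Call a point $x$ with $|x|\le\ell+h$ *separating* if:

- $[0,x]$ and $[x^-,x^+]$ lie in $X$;
- $m(x)\le h/2+\beta$;
- the two unsplit stems $\gamma*[y,0]*[0,x]*[x,x^\pm]$ have different colours.

We have $m(0)\le h/2$. Sliding $0^\pm$ to $z_\pm$ and straightening inside $B_y$ shows that $0$ is separating.

If $x$ is separating, (†) gives $|t|\le h/2$ with $h-\delta<d(x+te_n)\le m(x)+h/2-|t|$. Hence $|t|<\beta+\delta$, and
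$$m(x)>h/2-\delta,\qquad d(x)\ge h-3\beta .\tag{8}$$
For $z\in N(x^\pm)$, put $\nu_\pm=(x^\pm-z)/d(x^\pm)$. Then
$$(h-3\beta)^2\le|z-x|^2=\big(\tfrac h2+d(x^\pm)\big)^2-\tfrac h2\,d(x^\pm)\,|\nu_\pm\pm e_n|^2 .$$
Since $h/2-3\beta\le d(x^\pm)\le h/2+\beta$, it follows that
$$|\nu_\pm\pm e_n|^2\le40\beta/h .\tag{9}$$

*Step 2: a cylinder and a barrier.* Let $s\in(0,\ell]$ be maximal such that $\{|x'|<s,\ |x_n|\le h/10\}$ misses $Z$. Let $\mathcal C\subset X$ be the closure of this cylinder, and let $\Sigma$ be the set of separating points in $\mathcal C$. By (O) and (8), $\Sigma$ is compact and is relatively open in $\mathcal C\cap\{m\le h/2+\beta\}$.

If $s=\ell$, put $b(x')=\frac12|x'|^2$.

If $s<\ell$, there is a point $(o,z_n)\in Z$ with $|o|=s$ and $|z_n|\le h/10$. We then use a Hopf-type barrier with pole at $o$:
$$b(x')=\frac{\ell^2}2(1-w^a),\qquad w=\frac{s^2-|x'|^2}{|x'-o|^2}.$$
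On $\Sigma$, (8) gives $|x'-o|\ge h/2$. So $0\le w\le2s/|x'-o|\le4h^{-\alpha}$, and $\ell^2w^a\le4^ah^{7/4}\le\beta$.

In both cases $b(0)=0$ and $b\ge-\beta/2$ on $\Sigma$. Also $b=\ell^2/2$ at points of $\Sigma$ with $|x'|=s$.

*Step 3: minimization.* Put
$$\psi(x)=b(x')+100\beta h^{-2}x_n^2,$$
and let $x$ minimize $\psi-(1-m)^2$ on $\Sigma$. Comparison with the origin gives
$$-\beta/2\le\psi(x)\le\big(\tfrac h2-m(x)\big)\big(2-\tfrac h2-m(x)\big)\le2\delta .$$
Hence $m(x)\le h/2+\beta/2$, $|x'|<s$ and $|x_n|<h/10$. So $x$ is an unconstrained local minimum.

Take the functions of Lemma 4 at $x^\pm$ and translate them to functions $\phi_\pm$ near $x$. Then $\psi-\min_\pm(1-\phi_\pm)^2$ also has a local minimum at $x$.

If $\phi_+(x)\ne\phi_-(x)$, one of the functions $\psi-(1-\phi_\pm)^2$ is critical at $x$. This is impossible by (9), since $|\partial_n\psi|\le20\beta/h$. So Lemma 5 applies and gives
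$$\operatorname{tr}_g\big(\tfrac12D^2\psi-I\big)\big|_T\ge0 .\tag{10}$$

*Step 4: the contradiction.* By (9), unit vectors $\xi\in T$ satisfy $\xi_n^2=O(\beta/h)$ and $g(\xi)=1+O(\beta/h)$. So the $x_n^2$ term of $\psi$ contributes $O(\beta^2/h^3)=O(h^{1/3})$ to (10).

If $s=\ell$, then $\frac12D^2b\le\frac12I$.

If $s<\ell$, put $v=x'-o$, so that $w=-1-2\langle o,v\rangle/|v|^2$. For an absolute constant $A$,
$$|\nabla w|=\frac{2s}{|v|^2},\qquad\|D^2w\|\le\frac{As}{|v|^3},\qquad w\|D^2w\|\le\frac A2|\nabla w|^2 .$$
The vector $\nabla w$ is horizontal and $T$ is nearly horizontal. Therefore
$$\operatorname{tr}_gD^2(w^a)\ge a\,w^{a-2}\Big(\frac{a-1}2-An\Big)|\nabla w|^2 .$$
Fix $a\ge2An+2$. Then $\operatorname{tr}_gD^2b\le0$.

In both cases the left side of (10) is at most $-\frac{n-1}2+O(h^{1/3})$. This is negative when $h_0$ is small, a contradiction. ∎

*Proof of Theorem 1.* Put $A_1=\max(20,2h_0^{-2})$ and $C=A_1/\alpha+3$. Suppose that the constant stem at some point $p$ is split.

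Consider a split stem of length at most $C-3$, ending at a point $y$ with $d(y)=h$. If $h\le h_0$, extend it by Lemma 10. If $h>h_0$, extend it by Lemma 9 with $\psi=|x-y|^2$. In the second case the added length is at most $2$, and by (6) the value of $d$ drops by at least $h_0^2$.

Let $h'$ be the value of $d$ at the new endpoint. In both cases the added length is at most
$$A_1(h-h')h^{\alpha-1}\le\frac{A_1}\alpha\big(h^\alpha-h'^\alpha\big).$$
These bounds telescope. Starting from the constant stem, the total length therefore never exceeds $A_1/\alpha=C-3$, and the process continues indefinitely.

The endpoints satisfy $d\ge d_*$, so every step lowers $d$ by at least a fixed positive amount. This is impossible. Hence $X$ has property $\mathrm P(C)$ for the intrinsic distance, with $C$ depending only on $n$. Proposition 8 completes the proof. ∎
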